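\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conj}{Conjecture}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\textrm{E}}

\begin{document}

\title{\LARGE\textbf{Coexistence in the planar Kordzakhia--Lalley competition model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study a model in which several species spread on $\Z^2$ at the same rate, taking over both vacant sites and sites held by other species. Kordzakhia and Lalley proved that two species can both survive forever if the asymptotic shape of the Richardson model is uniformly curved, which is not known to hold. We remove this assumption in the plane. From any finite initial configuration, any number of species have positive probability of surviving together, each holding a positive fraction of the occupied region.

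\vspace{1cm}

\noindent \emph{Keywords:} Richardson's model, voter model, competing growth, coexistence.

\vspace{0.5cm}

\noindent AMS Subject Classification: Primary 60K35, Secondary 82B43.
\end{abstract}

\section{Introduction}

\noindent Kordzakhia and Lalley (2005) introduced a model for two equally strong species that colonize $\Z^d$ while they fight over the territory already colonized. They proved that both species can survive, provided that a conjectured curvature property of the underlying growth process holds. In this paper we prove, for $d=2$, that both can survive without any such hypothesis, and that the same is true for any finite number of species.\medskip

\noindent The underlying growth process is that of Richardson (1973), in which a vacant site becomes occupied, permanently, at a rate equal to its number of occupied neighbors. There is a norm $\mu$ on $\R^d$, the time constant, such that the time needed to reach a distant site $x$ is asymptotic to $\mu(x)$. The unit ball of $\mu$ is called the asymptotic shape.\medskip

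\noindent In the two-type version of H\"aggstr\"om and Pemantle (1998), a site keeps the type that reaches it first. For equal intensities, both types grow unboundedly with positive probability. This was shown by H\"aggstr\"om and Pemantle for $d=2$, by Garet and Marchand (2005) and Hoffman (2005) for all $d$, and by Deijfen and H\"aggstr\"om (2004) for a continuum analog. Hoffman (2008) extended the planar result to four types. For unequal intensities in the plane, coexistence has recently been ruled out by Amir \emph{et al} (2026).\medskip

\noindent In the Kordzakhia--Lalley model no site is ever safe. Each site is either vacant or has one of the types $1,\ldots,k$, and a site that does not have type $i$ acquires it at a rate equal to its number of type $i$ neighbors. The occupied set is thus a Richardson process, inside which the types evolve as in the voter model. Call a configuration \emph{admissible} if it has finitely many occupied sites and all $k$ types are present, and define
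$$
A=\{\textrm{all $k$ types are present at all times}\}.
$$
In the voter model a finite population dies out almost surely, so a type can only hope to survive by holding on to a part of the advancing front. The expected answer, of which Kordzakhia and Lalley proved a conditional version for $k=2$, is the following.

\begin{conj}\label{conj}
For $d\geq 2$ and every admissible initial configuration, $P(A)>0$.
\end{conj}

\noindent \textbf{Remark 1.1} The coexistence proofs for the two-type Richardson model do not apply directly. There the type of a site is decided by comparing two passage times, so a head start in some direction is never lost. Here the boundary between two types keeps moving after it has been formed, and one must show that it does not eventually travel all the way around the front.$\hfill\Box$\medskip

\noindent The hypothesis of Kordzakhia and Lalley (2005) is that the asymptotic shape is uniformly curved. As in Newman (1995), this makes the angular deviations of fast paths summable over scales. It has not been verified in any dimension. For $d=2$, OpenAI (2026) has announced that the shape is strictly convex with a $C^1$ boundary, and Janjigian \emph{et al} (2026) have adapted the differentiability proof to the corner growth model. These statements are qualitative, and do not by themselves give any summability. Our main result is that Conjecture \ref{conj} holds in the plane.

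\begin{theorem}\label{th:main}
Let $d=2$ and $k\geq 2$. For every admissible initial configuration we have $P(A)>0$. In fact, there is a constant $c>0$ such that, with positive probability, every type occupies at least $ct^2$ sites at all large times $t$.
\end{theorem}

\noindent \textbf{Remark 1.2} We do not settle the case $d\geq 3$. Planarity is needed in Lemma \ref{lem:chain} below, which relies on there being only one direction transversal to the growth.$\hfill\Box$\medskip

\noindent One step of our proof resembles the idea of Garet and Marchand, in the form given to it by Deijfen and H\"aggstr\"om (2004). One realizes the growth so that passage times are subadditive, and observes that increments which fall short of the time constant could be added up to a contradiction. They apply this along a line, to obtain a head start. We add up passage times along a chain of boxes, placed one after another as the weights are revealed, to show that a sharp corner of the shape would leave no room for favorable fluctuations. Since such fluctuations do occur, we get a quantitative bound on corners, Proposition \ref{prop:corner}. This is done in Section 2. In Section 3 we follow ancestral lines, as Kordzakhia and Lalley do, but we keep track of the normal to the shape instead of the direction. The bound makes the total turning of the normal small, and Theorem \ref{th:main} follows.

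We do not use the two recent works on differentiability, and we know only their announced results. Differentiability itself is not claimed as new, and parts of Section 2 may have counterparts in those works.

\section{Two couplings and a bound on corners}

\noindent From now on $d=2$. We write $|\cdot|$ for the Euclidean norm, and $c,C$ for positive constants that may change from line to line. Richardson processes with different starting points can be coupled in two natural ways, and we need both.\medskip

\noindent In the first, the edges carry independent exponential weights with mean 1. For a path $\pi$, let $T(\pi)$ be the sum of its weights and let $\Delta\pi$ be its last vertex minus its first. Let $T(x,y)$ be the minimum of $T(\pi)$ over paths from $x$ to $y$. The clock of an edge thus starts when the edge is reached, as in the coupling of Deijfen and H\"aggstr\"om (2004), and
\begin{equation}\label{eq:subadd}
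T(x,y)\leq T(x,z)+T(z,y).
\end{equation}

\noindent In the second, clocks run in absolute time. For each ordered pair $(x,y)$ of neighbors, arrows from $x$ to $y$ appear according to an independent Poisson process with rate 1. A \emph{route} is a path in space-time that moves forward in time and may jump along arrows. Let $T_s(x,y)$ be the time needed to reach $y$ by a route from $(x,s)$. For fixed $s,x,y$, it has the same law as $T(x,y)$. The competition model is obtained by letting $y$ take the type of $x$ at each arrow from $x$ to $y$ at which $x$ is occupied. The arrows will return in Section 3, and until then we work with the weights.\medskip

\noindent We quote two estimates, due to Alexander (1997) and Kesten (1993) respectively; see also Chapter 3 of Auffinger \emph{et al} (2017). For $x\in\Z^2$ with $|x|\geq 2$ and $0\leq u\leq c|x|^{1/2}$,
$$
\mu(x)\leq \E\, T(0,x)\leq \mu(x)+C|x|^{1/2}\log|x|,
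$$
$$
P\big(|T(0,x)-\E\, T(0,x)|\geq u|x|^{1/2}\big)\leq Ce^{-cu}.
$$
They imply that, for $r\geq 1$,
\begin{equation}\label{eq:conc}
P\big(|T(x,y)-\mu(y-x)|>r^{2/3}\big)\leq Ce^{-cr^{1/6}}\quad\textrm{if }|y-x|\leq r.
\end{equation}
(When $|y-x|<r^{1/2}$, bound $T(x,y)$ by the time of a fixed shortest path instead.)\medskip

\noindent For a unit vector $v$, let $e$ be $v$ rotated by a right angle and put $f_v(s)=\mu(v+se)$. This function is convex, and we denote its right derivative by $f_v'$. The sharpest corner that can be seen at angular resolution $s$ is measured by
$$
\omega(s)=\sup_{|v|=1}\big(f_v'(s)-f_v'(-s)\big),
$$
which is bounded and non-decreasing in $s$. The rest of this section is devoted to the following estimate.

\begin{prop}\label{prop:corner}
There is an $\alpha>0$ such that $\omega(s)\leq C(\log(1/s))^{-\alpha}$ for all $s\in(0,1/2]$.
\end{prop}

\noindent We will twice use the standard fact that, if $\tilde P$ has relative entropy at most $h$ with respect to $P$, then
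\begin{equation}\label{eq:entropy}
\tilde P(B)\geq q\quad\Rightarrow\quad P(B)\geq \exp\big(-(h+\log 2)/q\big).
\end{equation}

\noindent The first lemma says that a passage time which fluctuates on a large scale cannot have a sharp lower edge on that scale. For concave functions of Gaussian variables this follows from Ehrhard's inequality; compare Paouris and Valettas (2018). The device of rescaling a drift is also used by Chen (2023).

\begin{lemma}\label{lem:tail}
For $p\in(0,1)$ and $K\geq 1$ there are $p'>0$ and $w_0<\infty$ with the following property. Let $X=\min_\pi (T(\pi)-c_\pi)$, where $\pi$ ranges over a finite family of self-avoiding paths and the $c_\pi$ are real numbers. If
$$
P(X\leq t)\geq p\quad\textrm{and}\quad P(X\geq t+w)\geq p
$$
for some $t\in\R$ and $w\geq w_0$, then $P(X\leq t-Kw)\geq p'$.
\end{lemma}

\noindent \emph{Proof:} Write each weight as half the sum of the squares of two independent standard Gaussian variables. Then $X=X(g)$ is a function of a finite-dimensional standard Gaussian vector $g$.

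Let $g,h$ be any two vectors and let $\pi$ be optimal at $g+h$. The value of $T(\pi)-c_\pi$ at $g+mh$ is a quadratic polynomial $\varphi(m)$ with leading coefficient $\beta\leq |h|^2/2$, and
$$
\varphi(m)=m\varphi(1)-(m-1)\varphi(0)+m(m-1)\beta .
$$
Since $\varphi(1)=X(g+h)$ and $\varphi(0)\geq X(g)$, we get, for $m\geq 1$,
\begin{equation}\label{eq:extrap}
X(g+mh)\leq mX(g+h)-(m-1)X(g)+m^2|h|^2/2 .
\end{equation}

We now quote two facts that go back to F\"ollmer; see Lehec (2013). First, if $W$ is a standard Brownian motion and $u$ is an adapted process, then the law of $W_1+\int_0^1u_s\,ds$ has relative entropy at most $\frac12\E\int_0^1|u_s|^2ds$ with respect to the standard Gaussian law. Second, every law with finite relative entropy can be represented in this way, on a suitable filtered probability space, with equality.

Represent in this way the Gaussian law conditioned on $\{X\leq t\}$, whose relative entropy is at most $\log(1/p)$. Put $g=W_1$ and $h=\int_0^1u_s\,ds$. Then $X(g+h)\leq t$ almost surely and $\E|h|^2\leq 2\log(1/p)$. With $M=(4/p)\log(1/p)$, the event
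$$
\{X(g)\geq t+w,\ |h|^2\leq M\}
$$
has probability at least $p/2$. Take $m=K+2$ and $w_0=m^2M/2$. On this event, (\ref{eq:extrap}) gives $X(g+mh)\leq t-Kw$. By the first fact, the law of $g+mh$ has relative entropy at most $m^2\log(1/p)$, and the lemma follows from (\ref{eq:entropy}).$\hfill\Box$\medskip

\noindent Next we set up a proof by contradiction. Let $\delta\in(0,1/100]$ be a constant to be chosen later, and put $\varepsilon=\delta^2/100$. Let $D$ be large, and write $\sigma=1/D$ and $s_1=D^{-100}$. Until the end of the proof of Proposition \ref{prop:corner} we assume that, for some unit vector $v$, the function $f=f_v$ satisfies
\begin{equation}\label{eq:hyp}
2a:=f'(s_1)-f'(-s_1)>\max\{(1-\varepsilon)\omega(\sigma),\,2\sigma\}.
\end{equation}
The constants $c,C$ do not depend on $\delta$, $D$ or $v$, and the meaning of ``large $D$'' depends only on $\delta$.

Assumption (\ref{eq:hyp}) says that $f$ is nearly V-shaped. Indeed,
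\begin{equation}\label{eq:V}
f'(\sigma)-f'(s_1)+f'(-s_1)-f'(-\sigma)\leq\omega(\sigma)-2a\leq 4\varepsilon a .
\end{equation}
Let $\rho_+$ and $\rho_-$ be the linear functionals on $\R^2$ for which $s\mapsto\rho_\pm(v+se)$ is the tangent to $f$ at $\pm s_1$ with slope $f'(\pm s_1)$. By convexity and homogeneity, $\rho_\pm\leq\mu$ on all of $\R^2$. Define
$$
\rho=\tfrac12(\rho_++\rho_-),\qquad \eta=\tfrac12(\rho_+-\rho_-),\qquad \xi(x)=x\cdot v .
$$
Then $\eta(e)=a$, and $\eta(u)=0$ for a vector $u=v+s_0e$ with $|s_0|\leq s_1$. We use $\xi$ and $\eta$ as longitudinal and lateral coordinates. Since $x=\xi(x)u+\eta(x)e/a$ and $a>1/D$, we have $|x|\leq 2|\xi(x)|+D|\eta(x)|$. Furthermore,
\begin{equation}\label{eq:lower}
\mu(x)\geq\rho(x)+|\eta(x)|\quad\textrm{for all }x,
\end{equation}
and
\begin{equation}\label{eq:upper}
\mu(x)\leq\rho(x)+(1+4\varepsilon)|\eta(x)|+Cs_1\xi(x)\quad\textrm{if }|\eta(x)|\leq\frac{\xi(x)}{2D^2}.
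\end{equation}
To see (\ref{eq:upper}), note that such an $x$ is a non-negative multiple of $v+se$ for some $|s|\leq\sigma$. If $s_1\leq s\leq\sigma$, then (\ref{eq:V}) gives
$$
f(s)-\rho_+(v+se)\leq 4\varepsilon a(s-s_1)\leq 4\varepsilon\,\eta(v+se),
$$
and the case $-\sigma\leq s\leq -s_1$ is symmetric. If $|s|\leq s_1$, then $f(s)-\rho(v+se)\leq Cs_1$, because this holds at $s=s_1$ and both terms are Lipschitz in $s$.\medskip

\noindent An $(n,b)$-\emph{box} is a set of the form
$$
Q=\{x\in\Z^2:\ \xi_0\leq\xi(x)\leq\xi_0+n,\ |\eta(x)-\eta_0|\leq b\},\qquad \xi_0,\eta_0\in\R .
$$
Its \emph{left side} consists of its points with $\xi\leq\xi_0+1$, and its \emph{right side} of those with $\xi\geq\xi_0+n-1$. A \emph{crossing} is a self-avoiding path in $Q$ from the left side to the right side. The \emph{reduced time} of a path is
$$
R(\pi)=T(\pi)-\rho(\Delta\pi),
$$
which is additive under concatenation. We let $X(Q)$ be the smallest reduced time of a crossing of $Q$.

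For a box with $b\geq D^{12}$ and $n\leq 5b^4$, let $U(Q)$ be the event that
$$
|T(x,y)-\mu(y-x)|\leq\max\{|y-x|,b\}^{2/3}
$$
for all sites $x,y$ within distance $b^{11}$ of $Q$. By (\ref{eq:conc}) and a union bound, $P(U(Q))\to1$ as $D\to\infty$, uniformly in $Q$.\medskip

\noindent The next lemma resembles the Garet--Marchand argument. Under (\ref{eq:hyp}), stepping sideways into unexplored territory is almost free when time is measured against $\rho_+$. Any shortcut that is not rare could therefore be collected again and again.

\begin{lemma}\label{lem:chain}
Let $D$ be large and let $Q$ be an $(n,b)$-box with $D^{12}\leq b\leq D^{150}$ and $3\leq n\leq b^4$. With probability at least $1-4\delta$, every path $\pi$ in $Q$ that starts on the left side or ends on the right side satisfies
$$
R(\pi)>|\eta(\Delta\pi)|-\delta b .
$$
In particular, $P(X(Q)\leq-\delta b)\leq4\delta$.
\end{lemma}

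\noindent \emph{Proof:} Call a box \emph{fast} if it contains a path $\pi$ that starts on its left side and has $T(\pi)\leq\rho_+(\Delta\pi)-\delta b$. We show that $P(Q\textrm{ is fast})<\delta$. The same proof, with the lateral direction reversed, works for $\rho_-$. Paths that end on the right side are covered by applying the map $x\mapsto-x$ and reversing the path, which preserves $\Delta\pi$. These four bounds give the lemma.

Suppose that $P(Q\textrm{ is fast})\geq\delta$, and put $\ell=b^{5/4}$ and $N=\lceil b^6\rceil$. We construct lattice translates $Q_1=Q,Q_2,\ldots,Q_N$ of $Q$, together with sites $x_j,y_j\in Q_j$. If $Q_j$ is fast, let $x_j$ and $y_j$ be the first and last vertex of a path that shows this, selected by a fixed rule. If not, let $x_j=y_j$ be a site on the left side of $Q_j$. Then choose $Q_{j+1}$ so that its parameters $\xi_0$ and $\eta_0$ are within $C$ of $\xi(y_j)+\ell$ and of $\eta_0(Q)+3jb$, respectively.

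The boxes are disjoint, and the position of $Q_{j+1}$ depends only on the weights inside $Q_1,\ldots,Q_j$. Hence the events $\{Q_j\textrm{ is fast}\}$ are independent and have the probability of $\{Q\textrm{ is fast}\}$. For large $D$ there is therefore an outcome in $U(Q)$ for which at least $\delta N/2$ of the boxes are fast. We fix such an outcome, and note that all the boxes lie within distance $Cb^{10}$ of $Q$.

The vector $z=x_{j+1}-y_j$ satisfies $|\xi(z)-\ell|\leq C$ and $0\leq\eta(z)\leq6b$. Since $\ell\geq bD^3$, we have $|z|\leq3\ell$, and (\ref{eq:upper}) applies to $z$. Also $s_1\ell\leq b^{5/6}$. Thus
$$
T(y_j,x_{j+1})\leq\rho_+(z)+24\varepsilon b+Cb^{5/6}\leq\rho_+(z)+\delta^2b/4 .
$$
Now add up these bounds and those inside the boxes, using (\ref{eq:subadd}). The linear terms telescope, and we obtain
$$
T(x_1,y_N)\leq\rho_+(y_N-x_1)-\delta b\cdot\frac{\delta N}{2}+N\,\frac{\delta^2b}{4}\leq\mu(y_N-x_1)-\frac{\delta^2b^7}{4}.
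$$
But $U(Q)$ gives $T(x_1,y_N)\geq\mu(y_N-x_1)-Cb^{20/3}$. For large $D$ this is a contradiction.$\hfill\Box$\medskip

\noindent Say that the pair $(n,b)$ is \emph{slow} if $P(X(Q)\geq b/3)\geq1/2$ for every $(n,b)$-box $Q$. The two lemmas together force slowness to propagate to larger boxes. Part (a) below uses a perturbation of the kind familiar from lower bounds on fluctuations; compare Newman and Piza (1995) and Chatterjee (2019).

\begin{lemma}\label{lem:slow}
If $\delta$ is small enough and $D$ is large, then the following hold.
\begin{itemize}
\item[\rm{(a)}] The pair $(b^4,b)$ is slow for $b=D^{12}$.
\item[\rm{(b)}] If $(n,b)$ is slow, where $D^{12}\leq b\leq D^{149}$ and $3\leq n\leq b^4$, then $(5n,4b)$ is slow.
\end{itemize}
\end{lemma}

\noindent \emph{Proof:} Two constants $p_1,p_2>0$ will appear below. Neither depends on $\delta$, and we take $\delta$ so small that $4\delta<\min\{p_1,p_2\}$.\medskip

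\noindent (a) Let $n=b^4$ and suppose that $P(X(Q)<b/3)>1/2$ for some $(n,b)$-box $Q$. Multiply all weights in $Q$ by $1-\theta$, where $\theta=(nbD)^{-1/2}$. There are at most $CnbD$ such weights, and each contributes $-\log(1-\theta)-\theta\leq\theta^2$ to the relative entropy. The relative entropy of the new law is therefore at most $C$.

By (\ref{eq:upper}) we have $\rho(u)\geq c$, so every crossing satisfies $\rho(\Delta\pi)\geq c(n-2)-CbD\geq cn/2$. Its new reduced time is $(1-\theta)R(\pi)-\theta\rho(\Delta\pi)$, and $\theta n\geq b^{4/3}$. Hence, on $\{X(Q)<b/3\}$, the new value of $X(Q)$ is at most $-b$. By (\ref{eq:entropy}) we get $P(X(Q)\leq-b)\geq p_1$ for some constant $p_1>0$. This contradicts Lemma \ref{lem:chain}.\medskip

\noindent (b) We first claim that every $(n,b)$-box $Q$ satisfies
\begin{equation}\label{eq:upgrade}
P(X(Q)\leq3b/10)<1/200 .
\end{equation}
If not, we may apply Lemma \ref{lem:tail} with $p=1/200$, $K=20$, $t=3b/10$ and $w=b/30$. Writing $p_2$ for the resulting $p'$, we get $P(X(Q)\leq-b/3)\geq p_2$, which again contradicts Lemma \ref{lem:chain}.

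Next let $Q'$ be an $(n,4b)$-box, and let $\pi$ be a crossing of $Q'$. Suppose that the values of $\eta$ on $\pi$ lie in an interval of length $b$. Then $\pi$ is a crossing of one of the nine $(n,b)$-boxes with the same $\xi_0$ as $Q'$ and with lateral centers $\eta_0+jb$, $|j|\leq4$. Otherwise $\pi$ has a vertex whose lateral coordinate differs by more than $b/2$ from that of its first vertex. Split $\pi$ at this vertex. On the event of Lemma \ref{lem:chain} for $Q'$, the two parts together give
$$
R(\pi)>b/2-8\delta b\geq3b/10 .
$$
In view of (\ref{eq:upgrade}), it follows that
\begin{equation}\label{eq:wide}
P(X(Q')<3b/10)\leq9/200+4\delta\leq0.085 .
\end{equation}

Finally, let $Q''$ be a $(5n,4b)$-box and divide it into five consecutive $(n,4b)$-boxes. A crossing of $Q''$ contains successive crossings of all five: stop at the first visit to the right side of a box, and go back to the last previous visit to its left side. What remains of the path consists of six pieces, possibly trivial. The two ends of such a piece differ by at most $2$ in $\xi$ and at most $8b$ in $\eta$, and are thus within distance $b^{5/4}$. On $U(Q'')$, each piece has reduced time at least $-b^{5/6}$, by (\ref{eq:lower}). So (\ref{eq:wide}) shows that
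$$
X(Q'')\geq 5\cdot\frac{3b}{10}-6b^{5/6}\geq\frac{4b}{3}
$$
with probability at least $P(U(Q''))-0.425$, which exceeds $1/2$ for large $D$.$\hfill\Box$\medskip

\noindent \emph{Proof of Proposition \ref{prop:corner}:} Fix $\delta$ as in Lemma \ref{lem:slow}, let $D$ be large, and assume (\ref{eq:hyp}). Put $b_0=D^{12}$ and choose $j$ so that $b=4^jb_0$ lies in $[D^{144},4D^{144})$. By Lemma \ref{lem:slow}, the pair $(n,b)$ with $n=5^jb_0^4$ is slow. Since $5<4^{1.2}$ and $b_0\leq b^{1/12}$, we have $b\leq n\leq b^{1.44}$. Consequently
$$
n^{2/3}\leq b^{0.96}\quad\textrm{and}\quad s_1n\leq b^{0.96}.
$$

Let $Q$ be an $(n,b)$-box. Take sites $x$ and $y$ within distance $C$ of the two ends of its center line, with $\xi(x)\leq\xi_0$ and $\xi(y)\geq\xi_0+n$. Let $\gamma$ be the optimal path from $x$ to $y$, and assume that $U(Q)$ occurs. Then $T(\gamma)\leq Cn$, so $\gamma$ stays within distance $Cn$ of $x$. By (\ref{eq:upper}) we have $R(\gamma)\leq Cb^{0.96}$. By (\ref{eq:lower}), every subpath $\pi$ of $\gamma$ satisfies $R(\pi)\geq|\eta(\Delta\pi)|-Cb^{0.96}$. As $R$ is additive, it follows that
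$$
R(\pi)\leq Cb^{0.96}\quad\textrm{and}\quad|\eta(\Delta\pi)|\leq Cb^{0.96}
$$
for every subpath $\pi$. Hence $\gamma$ stays in the strip $|\eta-\eta_0|\leq b$ and contains a crossing of $Q$ with reduced time less than $b/3$. Since $P(U(Q))>1/2$, this contradicts slowness.

So (\ref{eq:hyp}) fails for every $v$ once $D$ is large. In other words, there is a $\sigma_0\in(0,1/2)$ such that
$$
\omega(\sigma^{100})\leq\max\{(1-\varepsilon)\omega(\sigma),\,2\sigma\}\quad\textrm{for all }\sigma\leq\sigma_0 .
$$
Induction gives $\omega(\sigma_0^{100^j})\leq C(1-\varepsilon)^j$ for all $j\geq0$. By monotonicity, the proposition holds with $\alpha=-\log(1-\varepsilon)/\log100$.$\hfill\Box$\medskip

\noindent In particular, $\mu$ is differentiable away from the origin, and by convexity $\nabla\mu$ is continuous there. Recall that $\nabla\mu$ is constant on rays, and that $\nabla\mu(y)\cdot x\leq\mu(x)$ with equality for $x=y$. We will use Proposition \ref{prop:corner} in the following form.

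\begin{lemma}\label{lem:turn}
Let $x,y\neq0$ and $0<\theta\leq1/16$. If $\nabla\mu(y)\cdot x\geq(1-\theta)\mu(x)$, then
$$
|\nabla\mu(x)-\nabla\mu(y)|\leq C(\log(1/\theta))^{-\alpha}.
$$
\end{lemma}

\noindent \emph{Proof:} We may assume that $x$ is a unit vector $v$. For $h=h_1v+h_2e$ with $|h|=\sqrt\theta$, we have
$$
\mu(v+h)=(1+h_1)f_v\Big(\frac{h_2}{1+h_1}\Big)\leq\mu(v)+\nabla\mu(v)\cdot h+|h|\,\omega(2|h|).
$$
On the other hand,
$$
\mu(v+h)\geq\nabla\mu(y)\cdot(v+h)\geq(1-\theta)\mu(v)+\nabla\mu(y)\cdot h .
$$
Taking $h$ in the direction of $\nabla\mu(y)-\nabla\mu(v)$ bounds the length of this difference by $\sqrt\theta\,\mu(v)+\omega(2\sqrt\theta)$. Now apply Proposition \ref{prop:corner}.$\hfill\Box$

\section{Proof of Theorem \ref{th:main}}

\noindent We begin by reducing the problem to a convenient family of initial configurations. The map $\nabla\mu$ is continuous and non-constant on $\R^2\setminus\{0\}$, so we can pick $k$ distinct values $\nu_1,\ldots,\nu_k$ of it. Choose $\kappa>0$ so small that the cones
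$$
V_i=\{x\neq0:\ |\nabla\mu(x)-\nu_i|\leq2\kappa\},\qquad i=1,\ldots,k,
$$
are disjoint. Write $\Lambda_L=\{x\in\Z^2:\mu(x)\leq L\}$. We call a configuration \emph{$L$-sectored} if its occupied set is $\Lambda_L$ and, for each $i$, all sites in $V_i\cap(\Lambda_L\setminus\Lambda_{L/2})$ have type $i$.

\begin{prop}\label{prop:start}
Fix an admissible initial configuration. For all large $L$, the configuration at time $1$ is $L$-sectored with positive probability.
\end{prop}

\noindent \emph{Proof:} By a move we mean copying the type of an occupied site to a neighboring site. Any finite sequence of moves has positive probability of being exactly what happens in one unit of time, so it is enough to find a suitable sequence.

Place a marker on one site of each type, and number the markers by non-decreasing first coordinate. For $j=k,\ldots,1$, shift marker $j$ by $3j$ steps to the right, copying its type along the way. No marker is overwritten, and afterwards any two markers are at distance at least $3$. Let $\Gamma$ be a square centered at the origin that contains all occupied sites well inside it. It does not depend on $L$, and it remains connected when markers are removed.

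Let $x\in V_i\cap(\Lambda_L\setminus\Lambda_{L/2})$, and take a monotone lattice path from $0$ to $x$ that stays within distance $2$ of the segment $[0,x]$. By convexity and the lattice symmetries, $\mu$ is non-decreasing in the absolute value of each coordinate, so the path lies in $\Lambda_L$. Rerouting it inside $\Gamma$ gives a path from the marker of type $i$ to $x$ that avoids the other markers. For large $L$, this path lies in $\Lambda_L$ and avoids $V_j\setminus\Lambda_{L/2}$ for all $j\neq i$. Copy type $i$ along it. After doing this for all $i$ and $x$, fill the remaining vacant sites of $\Lambda_L$ from occupied neighbors.$\hfill\Box$\medskip

\noindent It remains to show that a large sectored configuration is likely to keep its sectors forever. It is convenient to take $L$ to be an integer and to start the clock at time $L$.

\begin{theorem}\label{th:sectors}
Start the process at time $L$ from an $L$-sectored configuration. With probability tending to $1$ as $L\to\infty$, the following holds for all $t\geq4L$ and all $i$: every site $z$ with
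$$
t/2\leq\mu(z)\leq3t/4\quad\textrm{and}\quad|\nabla\mu(z)-\nu_i|<\kappa
$$
has type $i$ at time $t$.
\end{theorem}

\noindent The set $\{z:|\nabla\mu(z)-\nu_i|<\kappa\}$ is a non-empty open cone, so the theorem gives each type at least $ct^2$ sites for all large $t$. Since a type that has died out cannot reappear, Theorem \ref{th:main} follows from Proposition \ref{prop:start}, Theorem \ref{th:sectors} and the Markov property.\medskip

\noindent \emph{Proof of Theorem \ref{th:sectors}:} We use the construction with arrows, and write $S_t$ for the occupied set at time $t$. The \emph{free walk} from $(x,s)$ runs backward in time and jumps against every arrow that points to its current position. It is a simple random walk with jump rate $4$. Let $G_L$ be the event that, for all integers $N\geq L$ and $0\leq s\leq N$, and all $x,y\in\Lambda_{6N}$,

\begin{itemize}
\item[(i)] $|T_s(x,y)-\mu(y-x)|\leq CN^{2/3}$;
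\item[(ii)] the free walk from $(x,s)$ stays within distance $N^{2/3}$ of $x$ until time $0$.
\end{itemize}

\noindent By (\ref{eq:conc}), the standard tail bound for simple random walk and a union bound, $P(G_L)\to1$ for a suitable $C$. From now on we assume that $G_L$ occurs and that $L$ is large. The rest of the argument is deterministic.

Let $L\leq r\leq t$ and $\mu(x)\leq2t$. If there is a route from $(x,r)$ to $(y,t)$, then
\begin{equation}\label{eq:route}
\mu(y-x)\leq t-r+Ct^{2/3}.
\end{equation}
This follows from (i) with $N=\lceil t\rceil$ and $s=\lfloor r\rfloor$, which also shows that the route has no time to leave $\Lambda_{5N}$. Furthermore, for $t>L$,
\begin{equation}\label{eq:shape}
\Lambda_{t-Ct^{2/3}}\subseteq S_{t-}\subseteq S_t\subseteq\Lambda_{t+Ct^{2/3}} .
\end{equation}
The last inclusion comes from (\ref{eq:route}). For the first, let $y\notin\Lambda_L$ and apply (i) with $s=L$ to a site $x\in\Lambda_L$ within distance $C$ of $Ly/\mu(y)$.\medskip

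\noindent Now let $t\geq4L$ and let $z$ be as in the theorem. By (\ref{eq:shape}), $z\in S_t$. The \emph{ancestral line} $(Y_r)_{L\leq r\leq t}$ starts from $Y_t=z$ and runs backward in time. It jumps against an arrow that points to its position precisely when the tail of that arrow is occupied. We take it to be right-continuous. It is a route, and for each $r$ the site $Y_r$ has at time $r$ the type that $z$ has at time $t$.

Call a time $r$ \emph{frontal} if $\mu(Y_r)\geq r-r^{0.7}$. At any other time $r>L$, all neighbors of $Y_r$ are occupied by (\ref{eq:shape}), so the ancestral line moves as a free walk. Hence, for $L\leq r\leq r'\leq t$,
\begin{equation}\label{eq:free}
\mu(Y_{r'}-Y_r)\leq C(r')^{2/3}\quad\textrm{if no time in $(r,r')$ is frontal.}
\end{equation}
Indeed, if $r'-r\leq1$, this is (\ref{eq:route}). Otherwise take an integer $m\in[r'-1,r')$, and use (\ref{eq:route}) on $[m,r']$ and (ii) on $[r,m]$.

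There is at least one frontal time, since otherwise (\ref{eq:free}) would give $\mu(z)\leq L+Ct^{2/3}<t/2$. Choose a frontal time $t'$ within $1$ of the supremum of all frontal times. By (\ref{eq:route}) and (\ref{eq:free}), $\mu(z-Y_{t'})\leq Ct^{2/3}$. Thus
$$
\nabla\mu(z)\cdot Y_{t'}\geq\mu(z)-Ct^{2/3}\geq(1-Ct^{-1/3})\mu(Y_{t'}),
$$
and Lemma \ref{lem:turn} yields
\begin{equation}\label{eq:first}
|\nabla\mu(z)-\nabla\mu(Y_{t'})|\leq C(\log L)^{-\alpha}.
\end{equation}

\noindent Next we claim that the line stays near the front at all earlier times, in the sense that
\begin{equation}\label{eq:front}
\mu(Y_r)\geq r-Cr^{0.7}\quad\textrm{for all }r\in[L,t'].
\end{equation}
To see this, let $r'$ be the infimum of the frontal times in $[r,t']$. It is frontal by right-continuity, so (\ref{eq:free}) gives $\mu(Y_r)\geq r'-C(r')^{0.7}$. Since $\mu(Y_r)\leq r+Cr^{2/3}$, this forces $r'\leq2r$, and (\ref{eq:front}) follows.

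Suppose now that $L\leq r\leq r'\leq t'$ and $r'\leq r^{5/4}$. By (\ref{eq:route}), (\ref{eq:shape}) and (\ref{eq:front}),
\begin{eqnarray*}
\nabla\mu(Y_{r'})\cdot Y_r & \geq & \mu(Y_{r'})-\mu(Y_{r'}-Y_r)\\
& \geq & r-C(r')^{0.7}\\
& \geq & (1-Cr^{-1/8})\,\mu(Y_r).
\end{eqnarray*}
Lemma \ref{lem:turn} therefore gives $|\nabla\mu(Y_{r'})-\nabla\mu(Y_r)|\leq C(\log r)^{-\alpha}$. Apply this to consecutive terms of the sequence $r_j=\min\{L^{(5/4)^j},t'\}$, until it reaches $t'$. Together with (\ref{eq:first}), we obtain
$$
|\nabla\mu(z)-\nabla\mu(Y_L)|\leq C(\log L)^{-\alpha}\Big(1+\sum_{j\geq0}(4/5)^{\alpha j}\Big).
$$
The right hand side does not depend on $z$ or $t$, and it is less than $\kappa$ for large $L$. Hence $Y_L\in V_i$. By (\ref{eq:front}) we also have $Y_L\in\Lambda_L\setminus\Lambda_{L/2}$. So $Y_L$ has type $i$ at time $L$, and therefore $z$ has type $i$ at time $t$.$\hfill\Box$

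\section*{References}

\noindent Alexander, K. S. (1997): Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} \textbf{25}, 30-55.\medskip

\noindent Amir, G., Elboim, D. and Kozma, G. (2026): No coexistence in the two-type Richardson model when one side is stronger than the other, arXiv:2611.30382.\medskip

\noindent Auffinger, A., Damron, M. and Hanson, J. (2017): \emph{50 Years of First-Passage Percolation}, University Lecture Series \textbf{68}, Amer. Math. Soc.\medskip

\noindent Chatterjee, S. (2019): A general method for lower bounds on fluctuations of random variables, \emph{Ann. Probab.} \textbf{47}, 2140-2171.\medskip

\noindent Chen, W.-K. (2023): A Gaussian convexity for logarithmic moment generating function, preprint.\medskip

\noindent Deijfen, M. and H\"aggstr\"om, O. (2004): Coexistence in a two-type continuum growth model, \emph{Adv. Appl. Prob.} \textbf{36}, 973-980.\medskip

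\noindent Garet, O. and Marchand, R. (2005): Coexistence in two-type first-passage percolation models, \emph{Ann. Appl. Probab.} \textbf{15}, 298-330.\medskip

\noindent H\"aggstr\"om, O. and Pemantle, R. (1998): First passage percolation and a model for competing spatial growth, \emph{J. Appl. Prob.} \textbf{35}, 683-692.\medskip

\noindent Hoffman, C. (2005): Coexistence for Richardson type competing spatial growth models, \emph{Ann. Appl. Probab.} \textbf{15}, 739-747.\medskip

\noindent Hoffman, C. (2008): Geodesics in first passage percolation, \emph{Ann. Appl. Probab.} \textbf{18}, 1944-1969.\medskip

\noindent Janjigian, C., Rassoul-Agha, F. and Sepp\"al\"ainen, T. (2026): Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.\medskip

\noindent Kesten, H. (1993): On the speed of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} \textbf{3}, 296-338.\medskip

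\noindent Kordzakhia, G. and Lalley, S. P. (2005): A two-species competition model on $\Z^d$, \emph{Stoch. Proc. Appl.} \textbf{115}, 781-796.\medskip

\noindent Lehec, J. (2013): Representation formula for the entropy and functional inequalities, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{49}, 885-899.\medskip

\noindent Newman, C. M. (1995): A surface view of first-passage percolation, \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}, 1017-1023, Birkh\"auser.\medskip

\noindent Newman, C. M. and Piza, M. S. T. (1995): Divergence of shape fluctuations in two dimensions, \emph{Ann. Probab.} \textbf{23}, 977-1005.\medskip

\noindent OpenAI (2026): Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint, github.com/openai/math.\medskip

\noindent Paouris, G. and Valettas, P. (2018): A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} \textbf{46}, 1441-1454.\medskip

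\noindent Richardson, D. (1973): Random growth in a tessellation, \emph{Proc. Cambridge Philos. Soc.} \textbf{74}, 515-528.

\end{document}
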